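# Triangulating the $(\varphi,\Gamma)$-modules of the finite slope cohomology of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the finite slope overconvergent étale cohomology of a Shimura variety at a prime $p$ where the group is quasi-split. Using the Hodge–Tate period map we construct a filtration of its $(\varphi,\Gamma)$-module, and we show that each graded piece is de Rham up to twist by an explicit character. Hence these Galois representations are potentially trianguline. This holds in every degree, for every weight, and for Shimura varieties of every type.

## 1 Introduction.

Let $F$ be a finite extension of $\mathbf Q_p$ and let $V$ be a $p$-adic representation of its absolute Galois group $G_F$. Write $\mathrm D(V)$ for the $(\varphi,\Gamma)$-module of $V$ over the Robba ring. Following Colmez [Co], $V$ is *trianguline* if, after enlarging the coefficients, $\mathrm D(V)$ is a successive extension of objects of rank one. It is *potentially trianguline* if this holds over a finite extension of $F$. The notion grew out of a theorem of Kisin [Ki]:

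$(\ast)$ the Galois representation of an overconvergent modular eigenform of finite slope is trianguline at $p$.

Statement $(\ast)$ has been extended to many eigenvarieties by interpolation from classical points ([KPX], [Li], [He]; see [Ha] for the general expectation and [Mc] for a degree shifting argument). That method needs a dense set of classical points at which the Galois representations are understood at $p$. Classes outside the middle degree need not come with such points, and the Shimura varieties of exceptional type have no known moduli interpretation.

Andreatta and Iovita [AI1] proposed to compute the $(\varphi,\Gamma)$-module of an étale cohomology group as the cohomology of a period sheaf, with overconvergent Eichler–Shimura isomorphisms as an intended application. Such isomorphisms now exist in many cases ([AIS], [CHJ], [DRW], [BCGP]). They describe $V\otimes\mathbf C_p$, which is a single fibre of $\mathrm D(V)$. For modular curves there are also de Rham and crystalline maps [AI2]. In this paper we decompose $\mathrm D(V)$ itself.

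Let $(\mathbf G,\mathcal X)$ be a Shimura datum whose centre has no nontrivial $\mathbf Q$-anisotropic $\mathbf R$-split subtorus. Assume that $G=\mathbf G_{\mathbf Q_p}$ is quasi-split, with Borel subgroup $TN$. Let $F\subset\mathbf C_p$ be a finite Galois extension of $\mathbf Q_p$ which splits $G$ and contains the reflex field.

Let $\mathcal F\ell$ be the target of the Hodge–Tate period map. Each $T$-fixed point $w\in\mathcal F\ell$ determines a cocharacter $\mu_w$ of $T_F$ (see 2.3). A *weight* is a continuous character $\kappa\colon T_0\to R^\times$. Here $T_0\subset T(\mathbf Q_p)$ is the maximal compact subgroup and $R$ is a finite-dimensional commutative $\mathbf Q_p$-algebra. With $\chi_{\rm LT}\colon G_F\to\mathcal O_F^\times$ a Lubin–Tate character, put
$$\eta_w=\kappa\circ \mathrm N_{F/\mathbf Q_p}\circ\mu_w\circ\chi_{\rm LT}\colon G_F\longrightarrow R^\times .$$

Let $\mathrm H^i_\kappa$ be the étale cohomology of the Shimura variety with coefficients in the analytic induction of $\kappa$, and let $U$ be its compact Hecke operator at $p$ (see 2.2–2.5). A *finite slope subrepresentation* of $\mathrm H^i_\kappa$ is a finite-dimensional subspace stable under $R$, $G_F$ and $U$, on which $U$ is invertible. The subspaces of bounded slope are examples.

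**1.1 Theorem.** *Let $V\subset \mathrm H^i_\kappa$ be a finite slope subrepresentation. There are an ordering $w_1,\dots,w_q$ of the $T$-fixed points of $\mathcal F\ell$ and a filtration*
$$\mathrm D(V)=\mathrm{Fil}^0\supset \mathrm{Fil}^1\supset\dots\supset \mathrm{Fil}^q=0$$
*by saturated $R$-stable sub-$(\varphi,\Gamma)$-modules, such that $(\mathrm{Fil}^{j-1}/\mathrm{Fil}^j)(\eta_{w_j}^{-1})$ is de Rham for every $j$.*

**1.2 Corollary.** *(a) Every such $V$ is potentially trianguline.*

*(b) Suppose that $G$ is split, $F=\mathbf Q_p$, and $R$ is a field. Then every $R[G_{\mathbf Q_p}]$-subquotient of $V$ whose Sen weights are pairwise distinct modulo $\mathbf Z$ is trianguline.*

The weight may be integral or singular, and the slope may be critical. Since $R$ may have nilpotents, the theorem also applies to infinitesimal deformations of the weight. The proof uses no classical points, integral models or automorphic representations. It has two parts.

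I) *Local results* (§3). Over a small neighbourhood of $w$, we show that the Galois action on cohomology with $\mathbb B_{\rm dR}^+/t^k$-coefficients, twisted by $\eta_w^{-1}$, comes from a $\mathbf Z$-grading of a complex of Banach spaces. This excludes non-integral weights. It also excludes a nontrivial Fontaine operator, which is the main issue when $\kappa$ is integral.

II) *Global results* (§4, §5). We filter $\mathcal F\ell$ by open subsets contracted by the Hecke operator. The finite slope cohomology over each of them is coherent on every annulus of the Fargues–Fontaine curve. The kernels of the restriction maps are therefore subbundles on the whole curve, and I) describes the successive quotients.

Several ideas come from earlier work. Localization at the fixed points by Hecke dynamics is the method of higher Coleman theory [BP]. The finiteness argument is modelled on [Sch] and [KL]. The period sheaf of 3.2 is a thickening of the Higgs–Tate algebra of [AGT]. Sen and Fontaine operators on completed cohomology are studied in [Pa], [RC] and [Ji].

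The theorem falls short of the full expected generalization of $(\ast)$ in one respect. We do not compute the Weil–Deligne representations of the twisted graded pieces, which should be given by the Hecke eigenvalues at $p$. Where interpolation applies, it gives this finer information.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Cohomology near a fixed point. 4. Finite slope cohomology of period sheaves. 5. The filtration. 6. Appendix I: Galois modules spanned by eigenvectors. 7. Appendix II: Dynamics on the flag variety. References.

# I. Local Theory.

## 2 Preliminaries.

**2.1 The basic rings.** Put $\mathbf C=\mathbf C_p$, $\varpi=[p^\flat]\in A_{\inf}$ and $\xi=p-\varpi$. Let $B_k=B_{\rm dR}^+/\xi^k=(A_{\inf}/\xi^k)[1/p]$, a Banach algebra. Let $\chi$ be the cyclotomic character and $t$ its period.

For $I=[s,s']$, with $s<1<s'$ powers of $p$, let $B_I^+$ be the $\varpi$-adic completion of
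$$A_{\inf}[X,Y]/(\varpi^sX-p,\ XY-\varpi^{s'-s}).$$
Then $B_I=B_I^+[1/p]$ is the ring of the annulus $|\varpi|^{s'}\le|p|\le|\varpi|^s$. It is a principal ideal domain [FF], and $B_I\langle Z\rangle$ is noetherian [Ke]. The presentation gives the following facts.

- Each of $p,\varpi$ divides a power of the other.
- $B_I^+/\varpi^s=(\mathcal O_{\mathbf C}^\flat/\varpi^s)[X,Y]/(XY)$.
- The kernel and cokernel of $A_{\inf}/\xi^k\to B_I^+/\xi^k$ are killed by a power of $p$.
- Frobenius induces $B_I^+\cong B_{pI}^+$ when $ps<1$.

By [Be] and [FF], $(\varphi,\Gamma)$-modules are equivalent to $G_F$-equivariant vector bundles on the Fargues–Fontaine curve. These are compatible systems $(D_I)$ of finite free $B_I$-modules with semilinear $\varphi$ and continuous $G_F$-action. The module $\mathrm D(V)$ corresponds to $(V\otimes B_I)$. An object is de Rham if $D_I\otimes B_{\rm dR}$ has a Galois invariant basis. This can be checked over a finite extension of $F$.

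**2.2 The coefficients.** A pinning of $G$ gives a Galois stable Chevalley model of $G_F$. For rational $r>0$, the kernel of reduction modulo $p^r$ thus descends to an affinoid subgroup $\mathbb G_r=\overline N_rT_rN_r$ of $G^{\rm an}$. Put $K_n=\mathbb G_n(\mathbf Q_p)$.

Fix an order $R^+\subset R$. Fix an integer $r$ so large that $\kappa|_{T_r(\mathbf Q_p)}$ extends to a rigid analytic character of $T_r$ with values in the units of $R^+\otimes\mathcal O_{\mathbf C}$. We always take $n\ge n_0:=r+1$.

For $r\le r'\le r+1$, let $A_{r'}$ be the space of $R$-valued rigid functions on $\mathbb G_{r'}$ with $f(gb)=\kappa(b)^{-1}f(g)$ for $b\in T_{r'}N_{r'}$. The group $\mathbb G_{r'}$ acts by left translation. We have $A_{r'}=\mathcal O(\overline N_{r'})\otimes R$, and the lattice $A_{r'}^+=\mathcal O^+(\overline N_{r'})\otimes R^+$ is $K_n$-stable. For $r'<r''$ restriction is compact, so $A^+_{r'}/p\to A^+_{r''}/p$ has finite image.

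Call a subgroup $\mathbb G\subset G_F^{\rm an}$ *admissible* if it is conjugate to $\mathbb G_{r,F}$ by an element of $T(F)$. The same definition gives an $F$-Banach space $A(\mathbb G)=\mathcal O(\overline N\cap\mathbb G)\otimes_{\mathbf Q_p}R$ with an analytic action of $\mathbb G$. Let $\nu$ be a cocharacter of $T_F$. The monomials in the root coordinates give a decomposition
$$A(\mathbb G)=\widehat{\bigoplus}_{m\in\mathbf Z}A(\mathbb G)_m,\qquad \nu(z)\text{ acts on }A(\mathbb G)_m\text{ by }\kappa(\nu(z))z^m\quad(z\in1+p^r\mathbf Z_p).\tag{2.2.1}$$

**2.3 Shimura varieties.** Fix a neat level $K^p$ away from $p$, and let $\mathrm{Sh}_n$ be the Shimura variety of level $K^pK_n$. Put
$$\mathrm H^i_\kappa=\mathrm H^i\bigl(\mathrm R\varprojlim\nolimits_m\mathrm R\Gamma(\mathrm{Sh}_{n,\overline F},A_r^+/p^m)\bigr)[1/p].$$
It is computed by a finite complex of Banach spaces, and its subspaces of bounded slope are finite-dimensional continuous representations of $G_F$ (compare [Ha]).

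For a cone decomposition $\Sigma$, let $X_n=X_{n,\Sigma}$ be the toroidal compactification, viewed as a log adic space over $F$ of dimension $d$. Unless stated otherwise, $\Sigma$ is fixed, and is smooth and projective at level $n_0$. The tower $X_\infty=\varprojlim X_n$ is a pro-Kummer-étale $K_n$-torsor over $X_n$. We let groups act on the left. A $K_n$-module $A$ then defines the sheaf of equivariant maps $X_\infty\to A$, again written $A$.

We use the following results of [LZ] and [DLLZ2, §5]; see also [BP, §4.4] and [RC, §4]. There is an exact tensor functor $\mathbf L\mapsto\mathbf L_{\rm dR}$ from representations of $G$ to filtered vector bundles with log connection satisfying Griffiths transversality. It comes with filtered horizontal isomorphisms
$$\mathbf L_{\text{ét}}\otimes\mathcal O\mathbb B_{\rm dR,\log}\cong\mathbf L_{\rm dR}\otimes\mathcal O\mathbb B_{\rm dR,\log}.\tag{2.3.1}$$

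We normalize the Hodge cocharacter $\mu$ so that, étale locally, $\mathrm{Fil}^j\mathbf L_{\rm dR}$ is the sum of the $\mu$-weight spaces of weight $\le -j$. The two $\mathbb B^+_{\rm dR}$-lattices defined by (2.3.1) give the Hodge–Tate filtration of $\mathbf L_{\text{ét}}\otimes\widehat{\mathcal O}$. It has the type of the filtration by weights $\ge j$, whose stabilizer is a parabolic $P_\mu$. This defines the period map
$$\pi\colon X_\infty\longrightarrow\mathcal F\ell=G_F/P_\mu .$$
It is compatible with refinements of $\Sigma$ and with the action of $G(\mathbf Q_p)$, which permutes the cone decompositions.

For a $T$-fixed point $w$, let $\mu_w$ be the conjugate of $\mu$ in $T_F$ whose parabolic $P_w=N_wM_w$ is the stabilizer of $w$.

Every quasi-compact open $S\subset\mathcal F\ell$ is $K_n$-stable for large $n$. Then $\pi^{-1}(S)$ descends to a quasi-compact open $X_n(S)\subset X_n$. We write $S'\Subset S$ if the closure of $S'$ lies in $S$.

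**2.4 The complexes.** For an $\mathbf F_p$-local system $\mathbb L$ on the Kummer étale site we need three facts.

(P1) The map $\mathrm H^i(\mathrm{Sh}_{n,\overline F},\mathbb L)\otimes\mathcal O_{\mathbf C}/p\to \mathrm H^i(X_{n,\mathbf C},\mathbb L\otimes\mathcal O^+/p)$ is an almost isomorphism ([Sch, Thm. 5.1], [DLLZ1, Thms. 4.6.1 and 6.2.1]).

(P2) For quasi-compact opens $W'\Subset W$ of $X_{n,\mathbf C}$, the image of $\mathrm H^i(W,\mathbb L\otimes\mathcal O^+/p)$ in $\mathrm H^i(W',\mathbb L\otimes\mathcal O^+/p)$ is almost finitely generated. For rational subsets of toric charts this is [Sch, Lemma 5.6] and [DLLZ1, Prop. 6.1.1]. The general case is the Čech argument of [Sch, Lemmas 5.3, 5.4, 5.8], applied to nested charts inside $W$ which cover $W'$.

(P3) Refining $\Sigma$ changes $\mathrm H^i(W,\mathbb L\otimes\mathcal O^+/p)$ by an almost isomorphism.

To see (P3), note that a refinement is locally the pullback of a proper birational toric map $f$, and $\mathrm Rf_*\mathcal O=\mathcal O$ in every characteristic. Pass to a perfectoid cover of a toric chart which trivializes $\mathbb L$, and tilt. The Čech complex of the covering by cones becomes the completed perfection of an exact complex of affinoid algebras. Its integral version is almost exact, by the open mapping theorem and Frobenius.

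For $S$ stable under $K_n$ we define
$$\mathcal K^+(S)=\mathrm R\varprojlim_m\ \varinjlim_\Sigma\ \mathrm R\Gamma\bigl(X_{n,\Sigma}(S)_{\mathbf C},\,A_r^+\otimes\mathbb A_{\inf}/(p^m,\varpi^m)\bigr),$$
$$\mathcal K_I(S)=\bigl(\mathcal K^+(S)\,\widehat\otimes^{L}_{A_{\inf}}B_I^+\bigr)[1/p],\qquad \mathcal K_k(S)=\mathcal K_I(S)/\xi^k .$$
Completions and quotients of complexes are derived. The complex $\mathcal K^+(S)$ has commuting semilinear actions of $G_F$ and $\varphi$. Put $\mathbb B_k=\mathbb B^+_{\rm dR}/\xi^k$. By 2.1 and (P3),
$$\mathcal K_k(S)=\mathrm R\Gamma(X_n(S)_{\mathbf C},A_r\widehat\otimes\mathbb B_k).$$

If $K_n\subset\mathbb G$, we define $\mathcal K_k(S;\mathbb G)$ by the same formula with coefficients $A(\mathbb G)\widehat\otimes_F\mathbb B_k$. For $S'\subset S$, the complexes of the pair $(S,S')$ are the fibres of the restriction maps.

For a finite-dimensional subspace $V\subset\mathrm H^i_\kappa$, the map
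$$V\otimes B_k\longrightarrow \mathrm H^i(\mathcal K_k(\mathcal F\ell))\quad\text{is injective.}\tag{2.4.1}$$
Indeed, by (P1), $\mathcal K_k(\mathcal F\ell)$ is the completed tensor product with $B_k$ of the Banach complex computing $\mathrm H^\ast_\kappa$. Now take coordinates in an orthonormal $\mathbf Q_p$-basis of $B_k$.

**2.5 Hecke operators.** Let $\lambda$ be a strictly dominant cocharacter of $T$ defined over $\mathbf Q_p$, and put $h=\lambda(p)$. Then $h^{-1}\overline N_rh\subset\overline N_{r+1}$. The rule $(hf)(\bar n)=f(h^{-1}\bar nh)$ defines a map $A_{r+1}^+\to A_r^+$. It also defines a map $A(\mathbb G)\to A(\mathbb G')$ whenever $h^{-1}(\overline N\cap\mathbb G')h\subset\mathbb G$.

The double coset $K_nhK_n$ acts by pullback and trace:
$$(Uf)(x)=\sum_{k\in K_n/(K_n\cap hK_nh^{-1})}kh\,f(h^{-1}k^{-1}x).$$
This gives a map from the complex of $S$ to the complex of $\widetilde S$ whenever $h^{-1}\widetilde S\subset S$, and likewise for pairs. It commutes with $R$, with $G_F$ and, on $\mathcal K^+$, with $\varphi$.

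Let $K,K',K''$ be among the groups $K_n$. For $e$ large, the Iwahori factorization shows that $Kh^eK'/K'$ is represented by elements of $(K\cap TN)h^e$. This holds for all $e\geq1$ if $K=K'$. Multiplying representatives gives
$$[Kh^eK'][K'h^{e'}K'']=c\,[Kh^{e+e'}K''].$$
Here $c$ is a positive integer, equal to $1$ if $K'$ is $K$ or $K''$.

Consequently, replacing $h$ by $h^e$ replaces $U$ by $U^e$. Moreover, for $n'\ge n$ the operator $[K_{n'}h^eK_n]$ maps each finite slope subrepresentation of level $n$ isomorphically onto one of level $n'$.

**2.6 Topologies.** The complexes $\mathcal K_k$ are represented by complexes of Banach $B_k$-modules: take sections over a hypercovering by log affinoid perfectoid objects lying over $X_\infty$. We give cohomology the quotient topology.

By the open mapping theorem, a continuous quasi-isomorphism of Banach complexes induces homeomorphisms on cohomology. So the topology is independent of choices. After refining hypercoverings, restrictions and Hecke operators are continuous maps of such complexes.

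If a cohomology module of a complex of Banach $B_k$-modules has finite length, all its submodules are closed. This is again the open mapping theorem.

## 3 Cohomology near a fixed point.

Let $E/F$ be finite. By an *eigenvector* in a semilinear $G_E$-module we mean a vector on which $G_E$ acts through an integral power of $\chi$. This section proves the following theorem.

**3.1 Theorem.** *For each $T$-fixed point $w$ there are an admissible group $\mathbb G_w$ and an affinoid neighbourhood $D_w$ of $w$ with the following property. Let $K_n\subset\mathbb G_w$, and let $Q'\subset Q\subset D_w$ be $K_n$-stable quasi-compact opens. Then there is a finite extension $E/F$ such that, for all $i$ and $k$, the eigenvectors span a dense $B_k$-submodule of*
$$\mathrm H^i\bigl(\mathcal K_k(Q,Q';\mathbb G_w)\bigr)(\eta_w^{-1}).$$

It is essential in §5 that $\mathbb G_w$ and $D_w$ do not depend on $n$. For this reason all bounds below are taken at level $n_0$.

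**3.2 A convergent period sheaf.** Put $\mathcal O\mathbb B_k=\mathrm{Fil}^0\mathcal O\mathbb B_{\rm dR,\log}/\mathrm{Fil}^k$. Cover $X_{n_0}$ by finitely many étale affinoids $W$ with smooth toric coordinates $T_1,\dots,T_d$. We call them *charts*. Extracting all roots of the $T_i$ gives a $\widehat{\mathbf Z}(1)^d$-cover of $W_{\mathbf C}$. On this cover, by [DLLZ2, §2.3],
$$\mathcal O\mathbb B_k=\mathbb B_k[y_1,\dots,y_d],\qquad y_i=t^{-1}\log(T_i/[T_i^\flat]).$$
The $i$-th generator of the Galois group sends $y_i$ to $y_i-1$ and fixes the other variables. We have $t\nabla=\sum\partial_i\,d\log T_i$, where $\partial_i=\partial/\partial y_i$. Modulo $t$, a change of chart acts on the $y_i$ by an affine map whose linear part is the logarithmic Jacobian.

Choose a locally free $\mathcal O^+$-lattice in $\Omega^1_{\log}$; one exists on a suitable formal model. Shrink the charts so that the lattice has a basis $\sum_jJ_{ij}\,d\log T_j$, and put $z_i=\sum_jJ_{ij}y_j$. The $z_i$ are again polynomial generators. Modulo $t$, their transition maps are affine with linear part in $\mathrm{GL}_d(\mathcal O^+)$. By quasi-compactness the translation parts are bounded by some $\rho_0$.

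Hence for $\rho>\rho_0$ the Tate algebras $\mathbb B_k\langle z/\rho\rangle$ glue to a sheaf. Increase $\rho_0$ so that $\|J\|/\rho_0\le|p|^2$. Then, for $k=1$, each $\partial_i$ has norm at most $|p|^2$. Define
$$\mathcal O\mathbb B_k^\dagger=\varinjlim_{\rho\downarrow\rho_0}\mathbb B_k\langle z/\rho\rangle .$$

Termwise integration converges after any decrease of $\rho$. So for every Banach coefficient module $A$, the connection gives a Galois equivariant resolution
$$A\widehat\otimes\mathbb B_k\ \xrightarrow{\ \sim\ }\ A\widehat\otimes\mathcal O\mathbb B_k^\dagger\otimes t^{-\bullet}\Omega^\bullet_{\log}.\tag{3.2.1}$$
The completed tensor product is formed at each radius.

Call an affinoid $W'$ over $E$ *good* if it is obtained from a chart by adjoining the $m$-th roots of all the $T_i$, for some $m$, and then taking rational subsets and finite étale covers. Good affinoids form a basis of the Kummer étale site.

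**3.3 Lemma.** *Let $W'$ be good and let $A$ be an $F$-Banach space, viewed as a constant sheaf. Then $\mathrm R\Gamma(W'_{\mathbf C},A\widehat\otimes_F\mathcal O\mathbb B_k^\dagger)$ is $(A\widehat\otimes_F\mathcal O(W'))\widehat\otimes_EB_k$, placed in degree $0$.*

*Proof.* There is a natural map, and by dévissage we may take $k=1$. The remaining roots of the $T_i$ give a log affinoid perfectoid cover of $W'_{\mathbf C}$. Its ring is the completed direct sum of the $\mathcal O(W'_{\mathbf C})T^\alpha$ for $\alpha\in(\mathbf Q\cap[0,1/m))^d$. Cohomology is computed by the Koszul complex of the operators $\gamma_i-1$, for generators $\gamma_i$ of the Galois group.

On the summand indexed by $\alpha$, the generator $\gamma_i$ acts by $\zeta\exp(-m\partial_i)$. Here $\zeta$ is a root of unity, nontrivial if $\alpha_i\neq0$. In that case
$$|\zeta-1|\ge|p|>\|\exp(-m\partial_i)-1\|,$$
so $\gamma_i-1$ has an inverse bounded independently of $\alpha$. The part with $\alpha\ne0$ is therefore acyclic.

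For $\alpha=0$, the operator $\gamma_i-1$ is $\partial_i$ times an invertible power series in $\partial_i$. So the Koszul complex is isomorphic to the de Rham complex of the polydisc. In the limit over $\rho$, only the constants remain. $\square$

**3.4 Frames.** Fix $w$. A *frame* over $W'$ is a tensor isomorphism $e\colon\mathbf L\otimes\mathcal O\to\mathbf L_{\rm dR}$ which carries the sum of the $\mu_w$-weight spaces of weight $\le-j$ onto $\mathrm{Fil}^j$. Frames exist étale locally, so we may assume that each chart has one.

By (2.3.1), $g=e\circ\mu_w(t)$ is a tensor isomorphism $\mathbf L\otimes\mathcal O\mathbb B_k\to\mathbf L_{\text{ét}}\otimes\mathcal O\mathbb B_k$. Over $X_\infty$ it is an element of $G(\mathcal O\mathbb B_k)$, and
$$g(ax)=a\,g(x)\quad(a\in K_n),\qquad\sigma(g)=g\,\mu_w(\chi(\sigma))\quad(\sigma\in G_E).\tag{3.4.1}$$

Write $\bar g$ for $g$ modulo $t$. A vector $l$ of weight $m$ is sent by $g$ to $t^me(l)$. So $\bar g$ carries the filtration by weights $\ge j$ to the Hodge–Tate filtration. In other words, $\bar g\,w=\pi(x)$.

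By Griffiths transversality, $t\nabla(t^me(l))$ is, modulo $t$, a combination of vectors $t^{m+1}e(l')$ with $l'$ of weight $m+1$. Hence
$$\bar g^{-1}\partial_i\bar g\in\mathrm{Lie}\,N_w.\tag{3.4.2}$$

**3.5 Lemma.** *There are $\mathbb G_w$ and $D_w$ with the following property. Let $K_n\subset\mathbb G_w$, and let $Q\subset D_w$ be a $K_n$-stable quasi-compact open. Then, for some finite $E/F$, the space $X_n(Q)_E$ has a finite Kummer étale covering by framed affinoids on which $\bar g$ maps the polydisc $|z|\le p\rho_0$ into $\mathbb G_w$.*

*Proof.* Fix an affinoid neighbourhood $D^0$ of $w$ in the big cell $\overline N_ww$. Work over $\pi^{-1}(D^0)$, with the frames on the finitely many charts. Write
$$\bar g=u^-\,u\,m,\qquad u^-\in\overline N_w,\quad u\in N_w,\quad m\in M_w.$$
Since $u^-w=\pi(x)$, the factor $u^-$ does not depend on $z$. By (3.4.2), neither does $m$.

The entries of $u$ are polynomials in $z$ with coefficients in $\widehat{\mathcal O}$. By quasi-compactness, the values of $u$ on $|z|\le p\rho_0$ lie in a bounded subset of $N_w$. This subset does not depend on $n$. For $a$ large it is contained in
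$$\mathbb G_w=\mu_w(p)^{-a}\,\mathbb G_r\,\mu_w(p)^a .$$
Put $D_w=(\overline N_w\cap\mathbb G_w)w$. It lies in $D^0$ for $a$ large. Over $D_w$, both $u^-$ and $u$ lie in $\mathbb G_w$.

Now fix $n$ and $Q$. The point $m\in M_w(\widehat{\mathcal O})$ is defined on a pro-Kummer-étale covering of $X_n(Q)_{\mathbf C}$. The big cell of $M_w$ and its translates are open in affine space, and $\mathcal O$ is dense in $\widehat{\mathcal O}$. So, locally, there is $m_0\in M_w(\mathcal O(W'))$ with $mm_0^{-1}\in\mathbb G_w$. Here $W'$ is an affinoid at a finite stage of the covering, defined over a finite extension $E$.

Replace the frame $e$ by $em_0^{-1}$. This replaces $g$ by $gm_0^{-1}$, because $M_w$ centralizes $\mu_w$. The required condition now holds on a covering of $W'_{\mathbf C}$. By (3.4.1) and the inclusion $K_n\subset\mathbb G_w$, it does not depend on the lift to $X_\infty$. Finitely many such $W'$ cover $X_n(Q)_E$. $\square$

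**3.6 Lemma.** *For $E$ large enough there is a unit $b\in R\otimes B_{\rm dR}^+$ such that $\eta_w(\sigma)=\kappa(\mu_w(\chi(\sigma)))\,\sigma(b)b^{-1}$ for all $\sigma\in G_E$.*

*Proof.* For $\tau\in\mathrm{Gal}(F/\mathbf Q_p)$, the periods of the Lubin–Tate group give units $b_\tau\in B^+_{\rm dR}$ with
$$\tau\chi_{\rm LT}(\sigma)=\chi(\sigma)^{\delta_{\tau,1}}\,\sigma(b_\tau)b_\tau^{-1}.$$
Put $b'=\prod_\tau(\tau\mu_w)(b_\tau)\in T(B^+_{\rm dR})$. Then
$$\mathrm N_{F/\mathbf Q_p}\mu_w(\chi_{\rm LT}(\sigma))=\mu_w(\chi(\sigma))\,\sigma(b')b'^{-1}.$$
After multiplying $b'$ by an element of $T(E)$, for $E$ large, we may assume that $b'\in T_r(B^+_{\rm dR})$. Enlarge $E$ so that $\chi(G_E)\subset1+p^r\mathbf Z_p$, and take $b=\kappa(b')$. $\square$

**3.7 Proof of Theorem 3.1.** Take $\mathbb G_w$, $D_w$ and $E$ as in 3.5 and 3.6, and put $A=A(\mathbb G_w)$.

Let $W'$ be a good affinoid lying over one of the framed affinoids of 3.5. Power-boundedness can be tested modulo the nilpotent ideal $(t)$. So $g$ is a point of $\mathbb G_w$ with values in $\mathbb B_k\langle z/\rho\rangle$, for all $k$ and all $\rho\le p\rho_0$.

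By (3.4.1), acting by $g$ identifies the constant sheaf $A\widehat\otimes\mathcal O\mathbb B_k^\dagger$ on $W'_{\mathbf C}$ with the sheaf attached to the $K_n$-module $A$. Under this identification, $\sigma\in G_E$ acts on the constant factor $A$ through $\mu_w(\chi(\sigma))$.

By 3.3, the terms of (3.2.1) are then acyclic on $W'_{\mathbf C}$. Twist their sections by $\eta_w^{-1}$ and rescale by the unit $b$ of 3.6. By (2.2.1), these sections are *graded modules* in the following sense: they have the form $N\widehat\otimes_EB_k$, where $N=\widehat\bigoplus_{m\in\mathbf Z}N_m$ is an $E$-Banach space and $G_E$ acts on $N_m$ by $\chi^m$.

Choose compatible hypercoverings of $X_n(Q)_E$ and $X_n(Q')_E$ by finite disjoint unions of such $W'$. We obtain a complex $\mathcal N$ of graded modules, with continuous equivariant differentials, which computes the cohomology in the theorem. By Lemma 6.1, eigenvectors span a dense submodule of the module of cocycles $Z^i(\mathcal N)$.

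It remains to see that the surjection $Z^i(\mathcal N)\to\mathrm H^i(\mathcal K_k(Q,Q';\mathbb G_w))$ is continuous. On a perfectoid refinement of the hypercoverings, let $\mathcal C$ be the Banach complex of 2.6, and let $\mathcal D_\rho$ be the de Rham complex at radius $\rho$. There are continuous maps $\mathcal N\to\mathcal D_\rho\leftarrow\mathcal C$. They become quasi-isomorphisms in the limit over $\rho$.

For each $\rho$, consider the triples $(x,x',c)\in Z^i(\mathcal N)\times Z^i(\mathcal C)\times\mathcal D_\rho^{i-1}$ with $x-x'=dc$. They form a Banach space. The images of countably many of these spaces exhaust $Z^i(\mathcal N)$. By the theorems of Baire and Banach, one of them maps onto $Z^i(\mathcal N)$ by an open map. Hence $x\mapsto[x']$ is continuous. $\square$

# II. Global Theory.

## 4 Finite slope cohomology of period sheaves.

Let $S'\subset S$ be $K_n$-stable quasi-compact opens of $\mathcal F\ell$ with $h^{-1}S\Subset S$ and $h^{-1}S'\Subset S'$. Then $U$ acts on the complexes $\mathcal K^+$, $\mathcal K_I$, $\mathcal K_k$ of the pair $(S,S')$. Fix $P\in\mathbf Q_p[X]$ with $P(0)\ne0$, and let a superscript $P$ denote the cone of $P(U)$. This section proves the following theorem.

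**4.1 Theorem.** *(i) The $B_I$-modules $\mathrm H^i(\mathcal K_I^P)$ are finitely generated.*

*(ii) The submodule $\mathrm H^i(\mathcal K_k)_P$ of classes killed by a power of $P(U)$ has finite length. It has a complement on which $P(U)$ is bijective.*

*(iii) The $B_{\rm dR}^+$-module $\widehat{\mathrm H}^i(S,S')=\varprojlim_k\mathrm H^i(\mathcal K_k)_P$ is finitely generated. These modules fit into the long exact sequence of the pair, and there are natural injections*
$$\widehat{\mathrm H}^i/\xi^k\hookrightarrow\mathrm H^i(\mathcal K_k)_P,\qquad\widehat{\mathrm H}^i/P(U)\hookrightarrow\mathrm H^i(\mathcal K_I^P)\otimes_{B_I}B^+_{\rm dR}.$$

*(iv) $P(U)$ is nilpotent on $\widehat{\mathrm H}^i[1/t]$.*

Put $\Lambda^+=B_I^+\langle Z\rangle$, $\Lambda=\Lambda^+[1/p]$ and $\pi_0=\varpi^s$. The ring $\Lambda^+/\pi_0$ is of finite type over $\mathcal O_{\mathbf C}^\flat$, so it is almost noetherian [Za, Ch. 2]. Hence the almost finitely generated $\Lambda^+$-modules killed by a power of $\pi_0$ form a Serre subcategory. Call a map *negligible* if its image lies in this subcategory.

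**4.2 Lemma.** *For all $i$ and $m$, the operator $U$ is negligible on $\mathrm H^i(\mathcal K^+(S)\otimes^L\Lambda^+/\pi_0^m)$.*

*Proof.* For a quasi-compact open $W\subset X_n$, let $\mathrm H^i_m(W,r')$ be the analogous group formed on $W$ with coefficients $A^+_{r'}$. The operator $U$ factors through restriction from $(S,A_r)$ to $(K_nh^{-1}S,A_{r+1})$, and $K_nh^{-1}S\Subset S$. By (P3), it is enough to show that
$$\mathrm H^i_m(W,r')\longrightarrow\mathrm H^i_m(W',r'')$$
is negligible whenever $W'\Subset W$ and $r'<r''$.

For $m=1$, this map is a flat base change of
$$\mathrm H^i(W_{\mathbf C},A^+_{r'}/p\otimes\mathcal O^{\flat+}/\pi_0)\longrightarrow\mathrm H^i(W'_{\mathbf C},A^+_{r''}/p\otimes\mathcal O^{\flat+}/\pi_0).$$
The map on coefficients factors through a finite local system. A power of Frobenius identifies $\mathcal O^{\flat+}/\pi_0$ with $\mathcal O^+/p$. So (P2) applies.

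For $m>1$, insert an intermediate open and an intermediate radius. Use the long exact sequences of
$$0\to\Lambda^+/\pi_0^{m-1}\to\Lambda^+/\pi_0^m\to\Lambda^+/\pi_0\to0.$$
By induction, both restriction maps are negligible on the outer terms. So their composite is negligible on the middle term. $\square$

**4.3 Lemma.** *For every $e\ge0$, the cone of $p^e-ZU$ on $(\mathcal K^+\widehat\otimes^L\Lambda^+)[1/p]$ has finitely generated cohomology over $\Lambda$.*

*Proof.* Since $\Lambda$ is noetherian, we may assume $S'=\emptyset$. Let $\mathcal E$ be the cone before inverting $p$, and put $H=\mathrm H^i(\mathcal E)$. By 4.2, multiplication by $p^{2e}$ is negligible on $\mathrm H^i(\mathcal E/\pi_0^m)$. It is therefore negligible on the submodule $H/\pi_0^m$.

Put $c=\pi_0p^{2e}$, and choose $m$ so that $\pi_0c$ divides $\pi_0^m$. There is then a finitely generated submodule $H_0\subset H$ with $cH\subset H_0+\pi_0cH$. The module $c(H/H_0)$ is thus $\pi_0$-divisible. It is also derived $\pi_0$-complete, because such modules form an abelian subcategory. So it is zero, and $H[1/p]=H_0[1/p]$. $\square$

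**4.4 Proof of Theorem 4.1.** Put $z=Z/p^e$, and let $\mathcal E$ now denote the cone of $1-zU$ in 4.3. Let $P^*(z)$ be the reciprocal polynomial of $P$. Take $e$ so large that its roots lie in the disc $|Z|\le1$. Then, for all $N$,
$$\mathcal E/P^*(z)^N\cong\mathcal K_I^{P^N}.$$
The ring $\Lambda/P^*(z)$ is finite over $B_I$, so this proves (i).

The complex $\mathcal E/\xi$ has finitely generated cohomology over the principal ideal domain $\mathbf C\langle Z\rangle$. It is acyclic modulo $Z$. So its cohomology groups are torsion, hence finite-dimensional over $\mathbf C$. It follows that $\dim\mathrm H^i(\mathcal K_1^{P^N})$ is bounded independently of $N$. By dévissage, so is the length of $\mathrm H^i(\mathcal K_k^{P^N})$ for fixed $k$. Thus the kernels and cokernels of $P(U)^N$ on $\mathrm H^i(\mathcal K_k)$ have bounded length. Fitting's lemma gives (ii).

By (ii), the functor $(-)_P$ preserves our long exact sequences. So does the inverse limit, since the terms have finite length. This gives the sequence of the pair, and the exact sequence
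$$\widehat{\mathrm H}^i\xrightarrow{\ \xi^k\ }\widehat{\mathrm H}^i\longrightarrow\mathrm H^i(\mathcal K_k)_P.$$
The module $\widehat{\mathrm H}^i$ is $\xi$-adically separated and finite-dimensional modulo $\xi$, so it is finitely generated.

By (i), $\varprojlim_k\mathrm H^i(\mathcal K_k^P)=\mathrm H^i(\mathcal K_I^P)\otimes B^+_{\rm dR}$. The second injection of (iii) is the limit of the injections $\mathrm H^i(\mathcal K_k)_P/P(U)\hookrightarrow\mathrm H^i(\mathcal K_k^P)$.

For (iv), consider the characteristic polynomial of $P(U)$ on the torsion-free quotient of $\widehat{\mathrm H}^i$. Since $U$ commutes with $G_F$, its coefficients lie in $(B^+_{\rm dR})^{G_F}=F$. Modulo $\xi$ it is a power of $X$. So it is a power of $X$. $\square$

## 5 The filtration.

We now prove Theorem 1.1 and Corollary 1.2.

**5.1 Choices.** We make the following choices, in this order.

(a) Take $\mathbb G_w$ and $D_w$ as in Theorem 3.1, for every $w$.

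(b) Replace $h$ by a power. By Proposition 7.1 we obtain quasi-compact opens
$$\emptyset=S_0\subset S_1\subset\dots\subset S_N=\mathcal F\ell,\qquad h^{-1}S_j\Subset S_j .$$
Each fixed point $w$ is attached to exactly one index $j$, and then $h^{-1}S_j\smallsetminus hS_{j-1}\subset D_w$. For the other indices this difference is empty. We also arrange that $h^{-1}\overline N_rh\subset\mathbb G_w$ and $h^{-1}(\overline N\cap\mathbb G_w)h\subset\overline N_r$ for all $w$.

(c) Increase $n$ so that $K_n$ lies in every $\mathbb G_w$ and stabilizes every $D_w$, $S_j$ and $h^{\pm1}S_j$. By 2.5, $V$ is still a finite slope subrepresentation at this level.

(d) Choose $P$ with $P(0)\ne0$ and $P(U)V=0$. Replacing $P$ by a power does not change the modules $\widehat{\mathrm H}^i$. So by 4.1(iv) we may assume that $P(U)$ kills every $\widehat{\mathrm H}^i(S_j)[1/t]$.

**5.2 Construction.** Define
$$\mathrm{Fil}^j_I=\ker\Bigl(V\otimes B_I\longrightarrow\mathrm H^i\bigl(\mathcal K_I^P(S_j)\bigr)\otimes\mathrm{Frac}\,B_I\Bigr).$$
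This is a decreasing filtration of $V\otimes B_I$ by direct summands, stable under $R$ and $G_F$. By 4.1(iii) and (d),
$$\mathrm{Fil}_I^j\otimes B_{\rm dR}=\ker\Bigl(V\otimes B_{\rm dR}\longrightarrow\widehat{\mathrm H}^i(S_j)[1/t]\Bigr).\tag{5.2.1}$$
Clearly $\mathrm{Fil}^0_I=V\otimes B_I$, and $\mathrm{Fil}^N_I=0$ by (2.4.1).

By (5.2.1), the rank of $\mathrm{Fil}^j_I$ does not depend on $I$. For $I\subset I'$, the inclusion $\mathrm{Fil}^j_{I'}\otimes B_I\subset\mathrm{Fil}^j_I$ is then an inclusion of direct summands of equal rank. So it is an equality.

Frobenius is an automorphism of $\mathcal K^+(S_j)$ which commutes with $U$ and fixes the classes coming from $V$. So $\varphi(\mathrm{Fil}^j_I)=\mathrm{Fil}^j_{pI}$. By 2.1, we have defined saturated sub-$(\varphi,\Gamma)$-modules $\mathrm{Fil}^j\subset\mathrm D(V)$.

By (5.2.1) and the exact sequence of the pair,
$$(\mathrm{Fil}^{j-1}_I/\mathrm{Fil}^j_I)\otimes B_{\rm dR}\ \text{ is a subquotient of }\ \widehat{\mathrm H}^i(S_j,S_{j-1})[1/t],\tag{5.2.2}$$
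compatibly with $R$ and $G_F$.

**5.3 Proposition.** *Put $H_k=\mathrm H^i(\mathcal K_k(S_j,S_{j-1}))_P$. If $j$ is attached to no fixed point, then $H_k=0$. If $j$ is attached to $w$, there is a finite extension $E/F$ such that $H_k(\eta_w^{-1})$ is spanned by eigenvectors for every $k$.*

*Proof.* Put $Q=h^{-1}S_j$ and $Q'=Q\cap hS_{j-1}$. Then
$$h^{-1}Q\subset S_j,\qquad h^{-1}Q'\subset S_{j-1},\qquad h^{-1}S_j\subset Q,\qquad h^{-1}S_{j-1}\subset Q'.$$
So $U^2$ factors through the cohomology of the pair $(Q,Q')$. Also $U$ is invertible on $H_k$, since $P(0)\neq0$. In the first case $Q=Q'$, and so $H_k=0$.

In the second case, 5.1(b) lets us change the coefficients as well. Then $U^2$ is the composite
$$\mathcal K_k(S_j,S_{j-1})\longrightarrow\mathcal K_k(Q,Q';\mathbb G_w)\longrightarrow\mathcal K_k(S_j,S_{j-1}).$$
Since $Q=Q'\cup(Q\cap D_w)$, the Mayer–Vietoris sequence identifies the middle term with $\mathcal K_k(Q\cap D_w,Q'\cap D_w;\mathbb G_w)$. Theorem 3.1 applies to this complex.

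For $N'$ large, consider the continuous equivariant map
$$\mathrm H^i\bigl(\mathcal K_k(Q,Q';\mathbb G_w)\bigr)\longrightarrow\mathrm H^i\bigl(\mathcal K_k(S_j,S_{j-1})\bigr)\longrightarrow\mathrm H^i\bigl(\mathcal K_k^{P^{N'}}(S_j,S_{j-1})\bigr).$$
By 4.1(ii), the second arrow kills the complement of $H_k$ and is injective on $H_k$. Since $U^2H_k=H_k$, the composite has image $H_k$.

The target has finite length, so its submodules are closed (2.6). After twisting by $\eta_w^{-1}$, eigenvectors span a dense submodule of the source. Their images therefore span $H_k(\eta_w^{-1})$. $\square$

**5.4 Proof of Theorem 1.1.** If $j$ is attached to no fixed point, then $\mathrm{Fil}^{j-1}=\mathrm{Fil}^j$ by (5.2.2) and 5.3. Suppose that $j$ is attached to $w$. Let $M$ be the torsion-free quotient of $\widehat{\mathrm H}^i(S_j,S_{j-1})(\eta_w^{-1})$.

By 4.1(iii), $M/t^k$ is a subquotient of $H_k(\eta_w^{-1})$. By 5.3 and Lemma 6.2, $M[1/t]$ has a $G_E$-invariant basis. Subquotients of a trivial $B_{\rm dR}$-representation are trivial. So by (5.2.2), $(\mathrm{Fil}^{j-1}/\mathrm{Fil}^j)(\eta_w^{-1})$ is de Rham. Discarding the other indices gives the theorem. $\square$

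**5.5 Proof of Corollary 1.2.** Filter each graded piece by the saturations of its products with the powers of the nilradical of $R$. Then $\mathrm D(V)$ becomes a successive extension of objects with coefficients in fields. Each of them is a character twist of a de Rham object.

A de Rham $(\varphi,\Gamma)$-module is potentially semistable [Be]. After enlarging the coefficients, the $(\varphi,N)$-module of a semistable object has a stable complete flag. Such a flag gives a triangulation. This proves (a).

For (b), the filtration induces a saturated filtration on the $(\varphi,\Gamma)$-module of any subquotient. On each graded piece the Sen weights are congruent modulo $\mathbf Z$. By hypothesis each graded piece then has rank at most one. $\square$

## 6 Appendix I: Galois modules spanned by eigenvectors.

We use Tate's theorem [Ta]: $\mathbf C^{G_E}=E$, and $\mathrm H^0(G_E,\mathbf C(m))=\mathrm H^1(G_E,\mathbf C(m))=0$ for $m\ne0$. Graded modules were defined in 3.7.

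**6.1 Lemma.** *Let $f\colon N\widehat\otimes_EB_k\to N'\widehat\otimes_EB_k$ be a continuous, $B_k$-linear, $G_E$-equivariant map of graded modules. Then eigenvectors span a dense $B_k$-submodule of $\ker f$.*

*Proof.* Put $N[t]=N\otimes_EE[t]/t^k$, graded with $t$ in degree $1$. By Tate's theorem, the $\chi^m$-eigenspace of $B_k$ is $Et^m$ if $0\le m<k$, and is zero otherwise. Take coordinates in a homogeneous orthonormal basis of $N$. This shows that the $\chi^m$-eigenspace of $N\widehat\otimes B_k$ is the part of $N[t]$ of degree $m$. The same holds for $N'$.

So $f$ restricts to a graded map $f_0\colon N[t]\to N'[t]$. The kernel of $f_0$ is the completed sum of its homogeneous parts.

Choose an orthonormal $E$-basis of $\mathbf C$ and lift it to a bounded family in $B_k$. This is a topological basis of $B_k$ over $E[t]/t^k$. In this basis, $f$ is a completed direct sum of copies of $f_0$. Hence $\ker f$ is the closed $B_k$-span of $\ker f_0$. $\square$

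**6.2 Lemma.** *(i) Let $H$ be a semilinear $G_E$-module of finite length over $B_{\rm dR}^+$ which is spanned by eigenvectors. Then every equivariant subquotient of $H$ is spanned by eigenvectors.*

*(ii) Let $M$ be a finite free $B^+_{\rm dR}$-module with a semilinear $G_E$-action. If every $M/t^k$ is spanned by eigenvectors, then $M[1/t]$ has an invariant basis.*

*Proof.* (i) Write $H$ as a quotient of a finite sum of modules $B^+_{\rm dR}(m)$. The inverse image of a stable submodule of $H$ is a stable lattice in a trivial $B_{\rm dR}$-representation. Such a lattice equals $\mathrm{Fil}^0(D\otimes_EB_{\rm dR})$ for some filtered $E$-vector space $D$ [FF, §10.4]. So it has a basis of eigenvectors.

(ii) The action on each $M/t^k$ is continuous, since this module is a quotient of a finite sum of modules $B_k(m)$. Write $M/t=\bigoplus\mathbf C(m_i)$, and take $k>\max|m_i-m_j|$. Choose eigenvectors in $M/t^k$ which form a basis modulo $t$. Their weights are among the $m_i$.

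For $l\ge k$, the module $(t^lM/t^{l+1}M)(-m_i)$ is a sum of modules $\mathbf C(m)$ with $m>0$. Its $\mathrm H^0$ and $\mathrm H^1$ vanish. So our eigenvectors lift uniquely, step by step, to a basis of $M$ consisting of eigenvectors. Dividing them by powers of $t$ gives an invariant basis of $M[1/t]$. $\square$

## 7 Appendix II: Dynamics on the flag variety.

Embed $\mathcal F\ell$ in the projective space of an irreducible representation of $G_F$. Choose a basis $e_1,\dots,e_N$ of weight vectors, ordered so that
$$h^{-1}e_a=p^{c_a}e_a,\qquad c_1\le\dots\le c_N.$$
Extremal weights have multiplicity one, so the $T$-fixed points of $\mathcal F\ell$ are among the points $[e_a]$. We attach the fixed point $w=[e_j]$ to the index $j$.

Write $v_{\le j}$ and $v_{>j}$ for the parts of $v=\sum v_ae_a$ with $a\le j$ and $a>j$. With $\|\cdot\|$ the maximum norm, define
$$S_j=\{v\in\mathcal F\ell:\ \|v_{>j}\|\le\|v_{\le j}\|\}.$$
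These are quasi-compact opens. They increase from $S_0=\emptyset$ to $S_N=\mathcal F\ell$, and $h^{-1}S_j\subset S_j$.

**7.1 Proposition.** *Let $D_w$ be quasi-compact open neighbourhoods of the $T$-fixed points. For all sufficiently large even $e$ and all $j$:*

*(i) $h^{-e}S_j\Subset S_j$;*

*(ii) $h^{-e}S_j\smallsetminus h^eS_{j-1}$ lies in $D_w$ if $[e_j]=w\in\mathcal F\ell$, and is empty if $[e_j]\notin\mathcal F\ell$.*

*Proof.* Shrink each $D_w$ so that, on it, every other coordinate is at most $|p|^2$ times the coordinate belonging to $w$.

Fix $j\geq 1$, and rescale the action of $h$ by a scalar so that $c_j=0$. Write $v=v^++v^0+v^-$, according as $c_a<0$, $c_a=0$ or $c_a>0$. The points of $\mathcal F\ell$ with $v^+=v^-=0$ are fixed by $\lambda$. As $\lambda$ is regular, they are fixed by $T$. By compactness of the constructible topology there is an integer $e_0$ such that
$$\|v^+\|,\ \|v^-\|\le|p|^{e_0}\|v\|\quad\Longrightarrow\quad v\in D_w\ \text{ for some }w.\tag{7.1.1}$$
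Let $e=2e'$ with $e'>e_0$.

(i) Let $v\in S_j$, $v'=h^{-e'}v$ and $v''=h^{-e}v$. It is enough to show that $\|v''_{>j}\|<|p|\,\|v''_{\le j}\|$. If not, then
$$\|v'_{\le j}\|\ge\|v_{\le j}\|\ge\|v_{>j}\|\ge\|v'_{>j}\|\ge\|v''_{>j}\|\ge|p|\,\|v''_{\le j}\|\ge|p|\,\|v'_{\le j}\|.$$
It follows that
$$\|v'^+\|\le|p|^{e'}\|v''_{\le j}\|\le|p|^{e'-1}\|v'\|,\qquad\|v'^-\|\le|p|^{e'}\|v_{>j}\|\le|p|^{e'}\|v'\|.$$
By (7.1.1), $v'$ lies in some $D_w$. So one of $\|v'_{>j}\|$, $\|v'_{\le j}\|$ is at most $|p|^2$ times the other. This contradicts the chain of inequalities above.

(ii) Let $v\in h^{-e}S_j\smallsetminus h^eS_{j-1}$. Then $v\in S_j\smallsetminus S_{j-1}$, so $|v_j|=\|v\|$. From $h^ev\in S_j$ we get $\|v^-\|\le|p|^e\|v\|$. From $h^{-e}v\notin S_{j-1}$ we get $\|v^+\|\le|p|^e\|v\|$. By (7.1.1), $v$ lies in some $D_w$. Since $|v_j|=\|v\|$, we must have $w=[e_j]$. $\square$
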